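\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\td}{\operatorname{tr.deg}}

\begin{document}
\title[Failure of $\omega$-categoricity without Hecke correspondences]{Algebraic independence and the failure of $\omega$-categoricity without Hecke correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

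\begin{abstract}
Let $(x_1,y_1),\ldots,(x_m,y_m)$ be non-degenerate and non-algebraic solutions of the fourth order system over $\Q(t)$ which says that the periods of
\[
\frac{du}{\sqrt{u(u-1)(u-t)(u-x)(u-y)}}
\]
move along a projective line. We show that if the unordered pairs $\{x_i,y_i\}$ are distinct, then these solutions and their first derivatives are algebraically independent over $\C(t)$. The system is strongly minimal and geometrically trivial. It is nevertheless not $\omega$-categorical, because the Teichm\"uller curves of genus two provide infinitely many algebraic solutions. Unlike the earlier examples of this failure, it has no Hecke correspondences: its underlying foliation has exactly $120$ algebraic self-correspondences. We also show that for autonomous strongly minimal equations, $\omega$-categoricity fails in every order $n\geq3$.
\end{abstract}

\maketitle

\section{Introduction}
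In this paper we study the model theory of the system
\begin{equation}\label{system}
\begin{cases}
x''=T_4-T_3\,x'\\
y''=T_5-T_3\,y',
\end{cases}
\end{equation}
where $'=d/dt$, $(z_1,\ldots,z_5)=(0,1,t,x,y)$ and
\[
S_i=\frac12\sum_{j\neq i}\frac{(z_i'-z_j')^2}{z_i-z_j},\qquad T_i=S_i-(1-z_i)S_1-z_iS_2.
\]
We call it the \emph{genus two system}. Put $f(u)=\prod_i(u-z_i)$. The system says that the four periods of $du/w$ on the curve $w^2=f(u)$ satisfy a common linear equation of order two. It is thus the geodesic equation of a flat projective structure going back to Lauricella (cf.\ \cite{DM}, \cite{CHL}). A solution is \emph{non-degenerate} if the $z_i$ are distinct and
\[
\Delta:=\sum_{i=1}^5\frac{z_i'}{f_u(z_i)}\neq0 .
\]
The condition $\Delta=0$ defines a subsystem, which we discard. We write $\cX$ for the set of non-degenerate solutions.

Our motivation is the structure of geometrically trivial strongly minimal sets in differentially closed fields. Such a set is $\omega$-categorical when only finitely many solutions are algebraic over any given one, and this was long expected always to be the case. Hrushovski \cite{Hrushovski} proved it in order one over the constants. Freitag and Scanlon \cite{FS} found a counterexample, the third order equation of the $j$-function, and Casale, Freitag and Nagloo \cite{CFN} obtained others from arithmetic Fuchsian groups. Shimura varieties of higher dimension were treated by Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN} and by Pila and Scanlon \cite{PS}. In all of this work the cause of the failure is the same: Hecke correspondences produce infinitely many solutions from one. In their paper on the Lotka--Volterra system, Duan and Nagloo \cite{DN} conjecture $\omega$-categoricity for autonomous equations of order two. They point to the counterexamples of order three, and suggest that arithmetic Fuchsian groups may be the only source of failure.

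Our first result exhibits a source of a different kind.

\begin{thmx}\label{A}
The set $\cX$ is strongly minimal and geometrically trivial, but it is not $\omega$-categorical. It has infinitely many points in $\Q(t)^{alg}$. Among them are points parametrizing infinitely many Teichm\"uller curves with non-arithmetic Fuchsian groups.
\end{thmx}

The system is symmetric in $x$ and $y$. This symmetry turns out to account for every algebraic relation between non-algebraic solutions.

\begin{thmx}\label{B}
Let $K$ be a differential field containing $\Q(t)$. Let $(x_1,y_1),\ldots,(x_m,y_m)$ be non-degenerate solutions of \eqref{system} in an extension of $K$, none of them algebraic over $K$. If the unordered pairs $\{x_i,y_i\}$ are distinct, then
\[
\td_KK(x_1,y_1,x_1',y_1',\ldots,x_m,y_m,x_m',y_m')=4m.
\]
\end{thmx}

It follows that $\cX$ is orthogonal to every strongly minimal set whose generic solution is interalgebraic with infinitely many others, and so to all the Hecke examples. Nor are there Hecke correspondences hidden by the choice of $t$: the only algebraic self-correspondences of the foliation underlying \eqref{system} are the permutations of $z_1,\ldots,z_5$ (Corollary \ref{nohecke}). An arithmetic group is still present, as the monodromy group, but its commensurator produces no relations. Note also that the generic type of $\cX$ is minimal and trivial, yet not isolated over $\Q(t)$. See \cite{LM} for the relation between isolation and the Dixmier--Moeglin equivalence.

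The mechanism in Theorem \ref{A} needs a non-constant base field. Indeed, an autonomous strongly minimal set of order at least two has only finitely many constant points. For autonomous equations, our last result shows that neither order three nor Fuchsian groups are special.

\begin{thmx}\label{C}
For every $n\geq3$ there is an autonomous strongly minimal and geometrically trivial set of order $n$ which is not $\omega$-categorical. For $n\geq4$ it is orthogonal to all the Schwarzian equations of Fuchsian groups.
\end{thmx}

These sets are of the general kind considered in \cite{PS}. The new point is to use leaves of a tautological foliation, which gives constant coefficients, strong minimality and every order at once. Theorem \ref{C} shows that the conjecture of \cite{DN} cannot be extended to any higher order. We do not prove that conjecture, nor do we classify all failures of $\omega$-categoricity.

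The main tool is the Ax--Schanuel theorem for principal connections of \cite{BCFN}. The reduction to pairs of solutions follows \cite{BCFN} and \cite{PS}, and the passage to an arbitrary base field is a form of the argument in \cite{FS}. The Teichm\"uller curves are those of Calta \cite{Calta} and McMullen \cite{McM1,McM2}. Functional transcendence on strata of differentials was studied earlier by Klingler and Lerer \cite{KL}, Bakker and Tsimerman \cite{BT}, and Baldi and Urbanik \cite{BU}. Three steps are specific to our system. We show that algebraic solutions do not move in families, that the other solutions are Zariski dense in moduli space, and that no Hecke correspondence preserves the differentials with a double zero.

The paper is organized as follows. Section \ref{S2} collects what we need from differential algebra and Hodge theory, and interprets \eqref{system} in terms of periods. In Section \ref{S3} we first deduce Theorems \ref{A} and \ref{B} from three analytic statements, and then prove these. The proof of Theorem \ref{C} comes last.

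\section{Preliminaries}\label{S2}
All fields have characteristic zero. Definable sets are taken in a saturated differentially closed field (cf.\ \cite{Marker}). Let $K_0$ be a differential field. By a \emph{system of order $n$} over $K_0$ we mean an equation $a'=v(a)$ on a smooth, geometrically irreducible variety of dimension $n$ over $K_0$. If $a$ is a solution and $K\supseteq K_0$ is a differential field, then $K(a)$ is a differential field. We regard $\cX$ as a system of order $4$ over $\Q(t)$, with $a=(x,y,x',y')$.

\begin{defn}
A system of order $n\geq 1$ is \emph{strongly minimal} if $\td_KK(a)\in\{0,n\}$ for all $K\supseteq K_0$ and all solutions $a$. Such a system is \emph{geometrically trivial} if, for all $K$, any algebraically dependent family of solutions that are not algebraic over $K$ contains a dependent pair. It is \emph{$\omega$-categorical} if for each solution $a$, only finitely many solutions are algebraic over $K_0(a)$.
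\end{defn}

The first condition says that there is a unique non-algebraic type over each $K$, so it agrees with the usual notion. Two strongly minimal sets are \emph{non-orthogonal} if over some $K$ they have non-algebraic solutions which are interalgebraic. In that case they have the same order.

\begin{lem}\label{basechange}
Consider a system of order $n$ over $K_0$. Suppose that
\[
\td_{K_0}K_0(a_1,\ldots,a_m)=mn
\]
for all solutions $a_1,\ldots,a_m$ such that none is algebraic over $K_0$ and no two are interalgebraic over $K_0$. Let $K\supseteq K_0$ be a differential field. Then $\td_KK(a_1,\ldots,a_m)=mn$ whenever no $a_i$ is algebraic over $K$ and no two are interalgebraic over $K_0$. In particular, the system is strongly minimal and geometrically trivial.
\end{lem}
\begin{proof}
We may assume that $K$ is algebraically closed. Let $a=(a_1,\ldots,a_m)$ and $d=\td_KK(a)$. The algebraic locus of $a$ over $K$ is defined over a subfield of finite transcendence degree $e$ over $K_0$.

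The fraction field of the $N$-th tensor power of $K(a)$ over $K$ is a differential field containing $N$ independent copies of $a$. Solutions from different copies are not interalgebraic. By hypothesis, the $Nm$ solutions generate a field of transcendence degree $Nmn$ over $K_0$. Each copy lies on the locus of $a$, so $Nmn\leq e+Nd$. Letting $N$ grow gives $d=mn$.
\end{proof}

\begin{lem}\label{analytic}
Let $v$ be a vector field on a smooth variety $X$, both defined over a countable algebraically closed field $\cC\subset\C$. For any solutions $a_1,\ldots,a_m$, the differential field $\cC(a_1,\ldots,a_m)$ embeds over $\cC$ into a field of germs of meromorphic functions, with the $a_i$ going to holomorphic trajectories.
\end{lem}
\begin{proof}
The locus of $(a_1,\ldots,a_m)$ over $\cC$ is invariant under the product vector field. Take the trajectory through a complex point of this locus which is generic over $\cC$.
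\end{proof}

This applies to \eqref{system} when $t$ is added as a coordinate.

\subsection{Monodromy and the Ax--Schanuel theorem}
Let $G$ be an adjoint $\Q$-group with Hermitian symmetric domain $\Omega$, as in a connected Shimura datum. Each $\tau\in\Omega$ corresponds to a homomorphism $h_\tau\colon S^1\to G(\R)$. Let $Y$ be a smooth irreducible complex variety with a morphism to an arithmetic quotient of $\Omega$ (as an orbifold). We obtain a period map $\tau\colon\widetilde Y\to\Omega$, and a flat algebraic principal $G(\C)$-bundle $P\to Y$ with regular singularities.

The \emph{monodromy group} of $Y$ will mean the identity component $H$ of the Zariski closure of the image of $\pi_1(Y)$ in $G$. It does not change when $Y$ is replaced by a variety dominating it. We always pass to a finite \'etale cover of $Y$ for which that Zariski closure is connected. By \cite{Deligne1}, the Zariski closure of the horizontal leaf given by the rational structure is then a principal $H$-bundle $P_H\to Y$.

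\begin{fact}[{\cite[\S4.2]{Deligne2}, \cite{Andre}, \cite[\S3]{Moonen}}]\label{hodge}
The group $H$ is a semisimple $\Q$-subgroup of $G$. It is normalized by $h_\tau(S^1)$ for every $\tau$ in the image of the period map. This image lies in a single orbit of $H(\R)^+$.
\end{fact}

The next statement is \cite[Theorem A]{BCFN}, applied to $P_H$ and its translates. That theorem applies because semisimple groups are sparse, and a Zariski dense curve lies in no special subvariety.

\begin{fact}\label{AS}
Let $\Lambda$ be an irreducible germ of an analytic curve in a horizontal leaf of $P$, whose projection is Zariski dense in $Y$. Then the Zariski closure of $\Lambda$ has dimension at least $\dim H+1$.
\end{fact}

When we speak of the Zariski closure $Y$ of a germ of a curve, we remove its singular locus and move the base point of the germ if necessary.

\begin{lem}\label{goursat}
Suppose that $G$ is $\Q$-simple, and that $Y$ maps to an arithmetic quotient of $\Omega^m$ with period map $(\tau_1,\ldots,\tau_m)$. Suppose that its monodromy group $H\subsetneq G^m$ surjects onto each factor. Then for some $i<j$, the image $H_{ij}$ of $H$ in $G\times G$ is the graph of a $\Q$-automorphism $\psi$ of $G$. Moreover $h_{\tau_j}=\psi\circ h_{\tau_i}$.
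\end{lem}
\begin{proof}
The kernels of the two projections of $H_{ij}$ are normal $\Q$-subgroups of $G$. So $H_{ij}$ is either $G\times G$ or a graph. If every $H_{ij}$ were $G\times G$, then $H$ would be $G^m$, by the Goursat--Ribet lemma for the perfect Lie algebra of $G$. Finally, $(h_{\tau_i},h_{\tau_j})$ normalizes the graph of $\psi$ by Fact \ref{hodge}, and $G$ has trivial center.
\end{proof}

\subsection{The genus two system}
Let $M$ be the set of $(t,x,y)\in\C^3$ such that $0,1,t,x,y$ are distinct. The symmetric group $\mathfrak S_5$ acts on $M$: one relabels the five points, then applies the affine map sending the first two to $0$ and $1$.

For distinct $z_1,\ldots,z_5$, let $C$ be the genus two curve $w^2=f(u)$. The form $\omega=du/w$ has a double zero at infinity. Write $\partial_i$ for the Gauss--Manin derivative with respect to $z_i$, so that $\partial_i\omega$ is the class of $\omega/2(u-z_i)$. Write $\langle\ ,\ \rangle$ for the cup product.

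\begin{lem}\label{periods}
The following hold in $H^1_{dR}(C)$.
\begin{enumerate}
\item The classes $\partial_i\omega$ span, and $\sum\partial_i\omega=0$ is the only relation between them. Also $\sum z_i\partial_i\omega=-\frac32\omega$.
\item Along any curve $z(s)$ we have $\omega''=\sum_i(z_i''-S_i)\,\partial_i\omega$.
\item $\langle\omega,\omega'\rangle$ is a non-zero constant multiple of $\Delta$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $\sum c_i\,\omega/(u-z_i)=dg$. We may take $g$ odd under the hyperelliptic involution. It has at most simple poles at the $z_i$ and no others, so $g=q(u)/w$ with $\deg q\leq2$. At infinity, $dg$ vanishes to order $4-2\deg q$, while the left side vanishes to order at least $4$. So $q$ is constant, and this gives the stated relation. The five classes therefore span a space of dimension $4$. The last identity holds because the periods are homogeneous of degree $-\frac32$ in $z$.

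(2) For $i\neq j$, partial fractions give $(z_i-z_j)\partial_i\partial_j\omega=\frac12(\partial_i\omega-\partial_j\omega)$. By (1) we have $\sum_j\partial_i\partial_j\omega=0$. Hence
\[
\sum_{i,j}z_i'z_j'\,\partial_i\partial_j\omega=-\sum_{i<j}(z_i'-z_j')^2\,\partial_i\partial_j\omega=-\sum_iS_i\,\partial_i\omega .
\]

(3) In the local parameter $\xi=\sqrt{u-z_i}$, the leading terms of $\omega$ and $\partial_i\omega$ are $2f_u(z_i)^{-1/2}d\xi$ and $f_u(z_i)^{-1/2}\xi^{-2}d\xi$. The residue formula for the cup product shows that $\langle\omega,\partial_i\omega\rangle$ is a fixed non-zero multiple of $1/f_u(z_i)$.
\end{proof}

On the universal cover $\widetilde M$, identify $H^1(C,\Z)$ with a fixed symplectic lattice $V_\Z$. Let $\mathfrak H$ be the Siegel space of Hodge structures on $V_\Z$. We have two maps
\[
\tau\colon\widetilde M\to\mathfrak H,\qquad \varphi=[\omega]\colon\widetilde M\to\PP(V_\C)\cong\PP^3 .
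\]
Both are local biholomorphisms, the first by the local Torelli theorem and the second by Lemma \ref{periods}(1).

\begin{defn}
A \emph{line} is a non-constant holomorphic germ $c\colon(\C,0)\to M$ such that $\varphi\circ c$ takes values in $\PP(W)$, for a plane $W\subset V_\C$ on which $\langle\ ,\ \rangle$ is non-degenerate. A line is \emph{algebraic} if its image lies in an algebraic curve. We write $\hat c$ for the lift of $c$ to $\PP(TM)$ given by its tangent direction.
\end{defn}

Consider a germ $t\mapsto(t,x(t),y(t))$. By Lemma \ref{periods}, $\omega''$ lies in the span of $\omega$ and $\omega'$ if and only if
\[
z_i''-S_i=\alpha+\beta z_i+\lambda z_i'\qquad(1\leq i\leq5)
\]
for some functions $\alpha,\beta,\lambda$. The first three equations give $\alpha=-S_1$, $\beta=S_1-S_2$ and $\lambda=-T_3$. The last two then become \eqref{system}. So \emph{the germ is a line if and only if $(x,y)$ is a non-degenerate solution}. The curves $\hat c$ are the leaves of an algebraic foliation $\mathcal F$ on an open subset of the five-dimensional variety $\PP(TM)$. This foliation is preserved by $\mathfrak S_5$.

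We use two more results about genus two. Let $\mathfrak D\subset\mathfrak H$ be the locus of products of elliptic curves. Its complement is the locus of Jacobians.

\begin{fact}[{cf.\ \cite[Chapter IIIa]{Mumford}}]\label{theta}
For a curve of genus two, the six odd theta characteristics $\delta$ correspond to the six Weierstrass points. The differential at the origin of the theta function $\theta[\delta]$ is a non-zero holomorphic form with a double zero at the corresponding point.
\end{fact}

\begin{fact}[\cite{Calta}, \cite{McM1}, \cite{McM2}]\label{teich}
Let $D\geq5$ be a non-square integer congruent to $0$ or $1$ modulo $4$. Consider the curves of genus two whose Jacobian has real multiplication by the order of discriminant $D$, with an eigenform having a double zero. They form a non-empty finite union $\mathcal W_D$ of algebraic curves in moduli space. Each of these is a Teichm\"uller curve whose Fuchsian group is non-arithmetic, with trace field $\Q(\sqrt D)$.
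\end{fact}

\begin{exmp}
Let $\rho=(1+\sqrt5)/2$. Substitution shows that $(x,y)=(\rho(t-1),\,t-\rho)$ is a non-degenerate solution. Here the five points form an affinely regular pentagon.
\end{exmp}

\section{Proofs of the theorems}\label{S3}
Theorems \ref{A} and \ref{B} rest on the following three statements, which are proved in \S\ref{lines}.

\begin{lem}\label{countable}
Only countably many algebraic curves in $M$ contain a line. Consequently, every non-degenerate solution in $\C(t)^{alg}$ lies in $\Q(t)^{alg}$.
\end{lem}

\begin{lem}\label{dense}
A non-algebraic line is Zariski dense in $M$.
\end{lem}

\begin{thm}\label{ASlines}
Let $c_1,\ldots,c_m$ be non-algebraic lines such that $c_j\neq\sigma\circ c_i$ for all $i\neq j$ and all $\sigma\in\mathfrak S_5$. Then the Zariski closure of $(\hat c_1,\ldots,\hat c_m)$ in $\PP(TM)^m$ has dimension at least $4m+1$.
\end{thm}

In Theorem \ref{ASlines} the lines may be parametrized in any way.

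\begin{proof}[Proof of Theorem \ref{B}]
Suppose first that $K=\Q(t)$. By Lemma \ref{analytic}, we may assume that the solutions are holomorphic germs in $t$. They define lines $c_i=(t,x_i,y_i)$, which are non-algebraic by Lemma \ref{countable}.

Suppose that $c_j=\sigma\circ c_i$. Comparing first coordinates gives three distinct members $p,q,r$ of $\{0,1,t,x_i,y_i\}$ with $(r-p)/(q-p)=t$. By Lemma \ref{dense}, the functions $t,x_i,y_i$ are algebraically independent. So none of $p,q,r$ is $x_i$ or $y_i$. Among the orderings of $0,1,t$, only $(p,q,r)=(0,1,t)$ gives the ratio $t$. Hence $\{x_j,y_j\}=\{x_i,y_i\}$, and $i=j$. Theorem \ref{ASlines} now gives transcendence degree $4m$ over $\C(t)$, and hence over $\Q(t)$.

In particular, two non-algebraic solutions are interalgebraic over $\Q(t)$ exactly when they give the same unordered pair. The general case follows from Lemma \ref{basechange}.
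\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Strong minimality and geometric triviality follow from Theorem \ref{B}.

Let $D$ be a prime congruent to $1$ modulo $4$, and take a component of $\mathcal W_D$. Place the zero of the eigenform at infinity and label the other Weierstrass points. This gives an algebraic curve in $M$. After relabelling, $t$ is not constant on it, since otherwise all ratios $(z_k-z_i)/(z_j-z_i)$ would be constant.

Along this curve, $\omega$ stays in an eigenspace $W\subset V_\R$ of the real multiplication. The two eigenspaces are locally constant and orthogonal to each other, so $W$ is a non-degenerate plane. The curve thus defines an algebraic point of $\cX$, which lies in $\Q(t)^{alg}$ by Lemma \ref{countable}. The plane $W$ is spanned by $\omega$ and $\omega'$, and its field of definition is $\Q(\sqrt D)$. So different primes give different solutions. These infinitely many solutions are algebraic over any given one, and $\cX$ is not $\omega$-categorical.
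\end{proof}

\begin{cor}\label{nohecke}
\begin{enumerate}
\item Let $\mathcal Y$ be a strongly minimal set whose generic solution is interalgebraic with infinitely many others. Then $\cX$ is orthogonal to $\mathcal Y$.
\item Let $Z\subset\PP(TM)^2$ be an irreducible closed subvariety of dimension $5$ dominating both factors. If the two pull-backs of $\mathcal F$ to $Z$ agree, then $Z$ is the graph of an element of $\mathfrak S_5$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Otherwise, over some $K$ there is a finite-to-finite definable correspondence between cofinite subsets of $\cX$ and $\mathcal Y$. A generic point of $\cX$ is then interalgebraic over $K$ with infinitely many others. This contradicts Theorem \ref{B}.

(2) By Lemma \ref{countable}, the leaf through a very general point of $Z$ has the form $(\hat c_1,\hat c_2)$ with $c_1,c_2$ non-algebraic lines. Its Zariski closure has dimension at most $5$. By Theorem \ref{ASlines}, $c_2=\sigma\circ c_1$ for some $\sigma$. So $Z$ lies in the union of the graphs of the elements of $\mathfrak S_5$.
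\end{proof}

\subsection{Lines in genus two}\label{lines}
In this subsection $G=\mathrm{PGSp}_4$, which has dimension $10$. The fibre of $P\to M$ consists of the symplectic similitudes $g\colon H^1_{dR}(C)\to V_\C$, modulo scalars. Define
\[
\pi\colon P\to\PP(V_\C),\qquad \pi(g)=[g\omega].
\]
This map is algebraic and $G$-equivariant, and on the rational horizontal leaf it restricts to $\varphi$. We always lift germs of curves to this leaf. The map from $M$ to the moduli space of principally polarized abelian surfaces is dominant and has finite fibres. In particular, the monodromy group of $M$ is $G$.

\begin{proof}[Proof of Lemma \ref{countable}]
Let $Y$ be an algebraic curve containing a line with plane $W$, and let $H$ be its monodromy group. There are countably many possibilities for $H$, since it is defined over $\Q$. By Fact \ref{hodge}, $H\neq1$. The form $\omega$ and its derivative along $Y$ span a flat algebraic subbundle, so $H$ preserves $W$ and $W^\perp$. On each of these planes, the Lie algebra of $H$ acts either trivially or through $\mathfrak{sl}_2$.

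Suppose that $W$ and $W^\perp$ are non-isomorphic representations. Then they are the only $H$-stable planes. Since $\varphi$ is a local biholomorphism, $\varphi^{-1}(\PP(W))$ is a curve with countably many components. So $H$ leaves countably many possibilities for $Y$.

Suppose that they are isomorphic. Then $V_\C=V_1\otimes V_2$ with $\dim V_1=\dim V_2=2$, and the Lie algebra of $H$ is $\mathfrak{sl}(V_1)\otimes1$. Let $\tau$ be a period point of $Y$, and let $J$ be its complex structure on $V_\R$. By Fact \ref{hodge}, $J$ normalizes this Lie algebra. So $J=\xi\otimes1+1\otimes\eta$ with $\xi\in\mathfrak{sl}(V_1)$. Since $J$ is semisimple with only two eigenvalues, either $\xi=0$ or $\eta$ is scalar. If $\xi=0$, then $H(\R)^+$ fixes $\tau$, which is impossible because the orbit of $\tau$ contains a curve. So $\eta$ is scalar, and the Hodge subspace of $\tau$ has the form $v\otimes V_2$ with $v\in V_1$. These subspaces form a curve determined by $H$. Since the period map of $M$ is a local biholomorphism, there are again countably many possibilities for $Y$.

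Finally, a solution in $\C(t)^{alg}$ which is not in $\Q(t)^{alg}$ would have uncountably many conjugates under the automorphisms of $\C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dense}]
Suppose that the Zariski closure of a line $c$ is a surface $Y$, with monodromy group $H$. Let $\ell=\PP(W)$, and let $\Lambda\subset P_H$ be the lift of $c$. Then $\pi(\Lambda)$ is a non-constant germ in $\ell$. By Fact \ref{AS}, the Zariski closure of $\Lambda$ has dimension at least $\dim H+1$.

If $H=G$, then $\pi^{-1}(\ell)$ has codimension $2$ in each fibre of $P$. So its part over $Y$ has dimension $10<11$, a contradiction.

Now let $H\neq G$. The period image of $Y$ has real dimension $4$, so $\dim H\geq4$ by Fact \ref{hodge}. The only proper semisimple subalgebra of $\mathfrak{sp}_4(\C)$ of dimension greater than $3$ is $\mathfrak{sl}_2\times\mathfrak{sl}_2$, acting on a sum of two orthogonal planes. Hence $\dim H=6$ and $\dim P_H=8$. The orbits of $H$ on $\PP^3$ are two disjoint projective lines and their complement $O$.

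If $\ell$ is one of these two lines, then $P_H\cap\pi^{-1}(\ell)$ is closed and $H$-stable. It is therefore the preimage of a closed subset of $Y$. This subset contains $c$, so it is all of $Y$. Then $\varphi$ maps a surface into $\ell$, which is impossible.

Otherwise $\ell$ meets $O$, and $\pi$ maps a dense open subset of $\Lambda$ into $O$. By equivariance, the fibres of $\pi|_{P_H}$ over $O$ all have dimension $8-3=5$. So the Zariski closure of $\Lambda$ has dimension at most $6<7$, a contradiction.
\end{proof}

We next show that Hecke correspondences do not respect the double zero. For an odd characteristic $\delta$ and $\tau\in\mathfrak H$, let $\varphi_\delta(\tau)\in\PP(V_\C)$ be the class of the differential of $\theta[\delta](\,\cdot\,,\tau)$ at the origin. By Fact \ref{theta}, $\varphi=\varphi_\delta\circ\tau$ on $\widetilde M$ for a suitable $\delta$.

\begin{lem}\label{doublezero}
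Let $\gamma\in\mathrm{GSp}_4(\Q)$ preserve $\mathfrak H$, and let $\delta_1,\delta_2$ be odd characteristics. Suppose that $\varphi_{\delta_2}(\gamma\tau)=\gamma\varphi_{\delta_1}(\tau)$ on a non-empty open subset of $\mathfrak H$. Then $\gamma\in\Q^\times\mathrm{Sp}_4(\Z)$.
\end{lem}
\begin{proof}
We first show that each $\varphi_\delta$ is holomorphic on $\mathfrak H$, and that its critical locus is exactly $\mathfrak D$. Off $\mathfrak D$ it is a local biholomorphism, because $\varphi$ and $\tau$ are, and any Weierstrass point may be placed at infinity.

At a diagonal period matrix $\mathrm{diag}(\tau_1,\tau_2)$, the function $\theta[\delta]$ is the product of an odd and an even theta function of genus one. Its differential at the origin is a non-zero multiple of the invariant form on one of the two elliptic curves. So $\varphi_\delta$ is holomorphic there, and on the diagonal matrices it depends on only one of $\tau_1,\tau_2$. These points are therefore critical. The same holds on all of $\mathfrak D$, since $\mathrm{Sp}_4(\Z)$ permutes the maps $\varphi_\delta$ and is transitive on the components of $\mathfrak D$.

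By analytic continuation, the assumed identity holds on all of $\mathfrak H$. Hence $\gamma\mathfrak D=\mathfrak D$.

The components of $\mathfrak D$ correspond to the decompositions of $V_\Z$ into two orthogonal unimodular planes. At a very general point of a component, the two projectors of the decomposition are the only non-trivial idempotent endomorphisms of the rational Hodge structure. So conjugation by $\gamma$ permutes the set of all these projectors. It therefore normalizes the ring $R\subseteq\mathrm{End}(V_\Z)$ that they generate.

We claim that $R=\mathrm{End}(V_\Z)$. Take a symplectic basis $a_1,b_1,a_2,b_2$. Let $e$ and $e'$ be the orthogonal projectors onto the planes spanned by $a_1,b_1$ and by $a_1+a_2,b_1$. Then $(1-e)e'e$ sends $a_1$ to $a_2$ and kills the other basis vectors. Conjugating by $\mathrm{SL}_2(\Z)\times\mathrm{SL}_2(\Z)$ and by the exchange of the two planes gives, up to sign, all matrix units in the two off-diagonal blocks. Their products give the remaining matrix units, which proves the claim.

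The normalizer of $\mathrm{End}(V_\Z)$ in $\mathrm{GL}_4(\Q)$ is $\Q^\times\mathrm{GL}_4(\Z)$. Since $\gamma$ has positive multiplier, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ASlines}]
Let $W_i$ be the plane of $c_i$. Let $Y$ be the Zariski closure of $(c_1,\ldots,c_m)$ in $M^m$, with monodromy group $H\subseteq G^m$, and let $\Lambda\subset P^m$ be the lifted curve. By Lemma \ref{dense}, $Y$ dominates each factor. So $H$ surjects onto each factor.

\medskip
\noindent\textbf{Case 1:} $H=G^m$.

Let $Z$ be the Zariski closure of $(\hat c_1,\ldots,\hat c_m)$. A point of $\PP(TM)$ determines a plane in $H^1_{dR}(C)$, spanned by $\omega$ and its derivative in the given direction. Let $\hat Z$ be the variety of pairs consisting of a point of $Z$ and a tuple $(g_1,\ldots,g_m)\in P^m$ over it, such that $g_i$ carries the $i$-th plane onto $W_i$.

The stabilizer of $W_i$ in $G$ has dimension $6$, so $\dim\hat Z\leq\dim Z+6m$. The image of $\hat Z$ in $P^m$ contains $\Lambda$. By Fact \ref{AS}, $\dim Z+6m\geq10m+1$, as required.

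\medskip
\noindent\textbf{Case 2:} $H\neq G^m$.

We derive a contradiction. The group $G$ has no outer automorphisms. By Lemma \ref{goursat}, after keeping only two of the lines we may assume that $m=2$ and
\[
H=\{(h,\gamma h\gamma^{-1}):h\in G\},\qquad\tau_2=\gamma\tau_1,
\]
for some $\gamma\in\mathrm{GSp}_4(\Q)$ preserving $\mathfrak H$. Since $\tau_1$ determines $\tau_2$, we have $\dim Y=3$. Write $\varphi_1,\varphi_2$ for the two maps $\widetilde Y\to\PP(V_\C)$. Over $p\in\widetilde Y$, the points of $P_H$ are indexed by $h\in G(\C)$, and the two maps $\pi_1,\pi_2$ take the values
\[
\pi_1=h\varphi_1(p),\qquad\pi_2=\gamma h\gamma^{-1}\varphi_2(p).
\]

Let $E=P_H\cap\pi_1^{-1}(\PP(W_1))$. Its fibres over $Y$ are preimages of a projective line under an orbit map $G\to\PP^3$, whose stabilizer is a connected parabolic subgroup. So $E$ is irreducible of dimension $3+8=11$. It contains $\Lambda$, and by Fact \ref{AS} it is the Zariski closure of $\Lambda$. Hence $\pi_2(E)\subseteq\PP(W_2)$.

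Fix $p$. Let $v_1$ and $v_2$ be vectors representing $\varphi_1(p)$ and $\gamma^{-1}\varphi_2(p)$. We have shown that for $h\in\mathrm{Sp}_4(\C)$,
\[
hv_1\in W_1\ \Longrightarrow\ hv_2\in\gamma^{-1}W_2 .
\]
Choose $h$ with $hv_1\in W_1$, and let $Q$ be the stabilizer of $\C v_1$ in $\mathrm{Sp}_4(\C)$. Applying the implication to the elements of $hQ$ shows that $Qv_2$ spans a subspace of dimension at most $2$. The only non-zero $Q$-stable subspaces are $\C v_1$, $v_1^\perp$ and $V_\C$, of dimensions $1$, $3$ and $4$. So $v_2\in\C v_1$. This proves that $\varphi_2=\gamma\varphi_1$.

The image of $\tau_1$ contains an open subset of $\mathfrak H$. By Lemma \ref{doublezero}, we may therefore take $\gamma\in\mathrm{Sp}_4(\Z)$. By Torelli's theorem, at each point of $Y$ there is an isomorphism between the two curves which matches the two forms $\omega$ up to a scalar. It sends the double zero to the double zero. So it induces an affine map of the $u$-line carrying one set of five branch points onto the other.

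Thus $Y$ lies in the union of the graphs of the elements of $\mathfrak S_5$. Being irreducible, it lies in one of them. So $c_2=\sigma\circ c_1$ for some $\sigma$, contrary to the hypothesis.
\end{proof}

\subsection{Autonomous equations of every order}
We now prove Theorem \ref{C}. Put $r=n-2\geq1$. Choose a totally real field $F$ of degree $r$, and a quaternion division algebra $A$ over $F$ which is split at all real places. Let $G$ be the $\Q$-simple adjoint group with $G(\Q)=A^\times/F^\times$. Then $G(\R)^+=\mathrm{PSL}_2(\R)^r$ acts on $\HH^r$. Let $\Gamma$ be a torsion-free arithmetic subgroup of $G(\Q)^+=G(\Q)\cap G(\R)^+$. The quotient $\Sigma=\Gamma\backslash\HH^r$ is a smooth projective variety. By GAGA, the flat bundle
\[
P=\Gamma\backslash(\HH^r\times G(\C))\longrightarrow\Sigma
\]
is algebraic, and so is the map $\pi\colon P\to(\PP^1)^r$ given by $\pi(z,g)=g^{-1}z$. On each horizontal leaf, $\pi$ is a local biholomorphism.

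Let $P_1=\pi^{-1}(\C\times\{0\}^{r-1})$, and let $s\colon P_1\to\C$ be the first coordinate of $\pi$. There is a unique horizontal vector field on $P_1$ for which $s'=1$, and it is algebraic. Let $B\subset\mathrm{PGL}_2(\C)$ be the stabilizer of $0$. Let $N=\mathbb G_a\times B^{r-1}$, where $\mathbb G_a$ is the group of translations in the first factor. The right action of $N$ preserves $P_1$ and the vector field. We obtain a vector field $v$ on
\[
X=P_1/N\cong\pi^{-1}(0,\ldots,0)/(1\times B^{r-1}).
\]
This is a principal $B$-bundle over $\Sigma$, so $\dim X=r+2=n$. The field $v$ vanishes nowhere, since it has non-zero projection to $\Sigma$.

The trajectories of $v$ are the images $a_c$ of the curves $s\mapsto(c(s),g)$ in $P_1$, where
\begin{equation}\label{leaf}
c(s)=(g_1\cdot s,\ g_2\cdot0,\ \ldots,\ g_r\cdot0)\in\HH^r .
\end{equation}
Two germs of this form give the same trajectory exactly when they differ by an element of $\Gamma$.

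For $\gamma\in G(\Q)^+$, the same construction with $\Gamma\cap\gamma^{-1}\Gamma\gamma$ gives a finite algebraic correspondence on $X$ which preserves $v$ and relates $a_c$ to $a_{\gamma c}$. Fix a countable algebraically closed field $\cC\subset\C$ over which $X$, $v$ and all these correspondences are defined.

\begin{thm}\label{hilbert}
Let $c_1,\ldots,c_m$ be germs of the form \eqref{leaf}, lying in distinct orbits of $G(\Q)^+$. Then
\[
\td_{\C(s)}\C(s,a_{c_1},\ldots,a_{c_m})=mn .
\]
\end{thm}
\begin{proof}
Let $Y$ be the Zariski closure of the image of $(c_1,\ldots,c_m)$ in $\Sigma^m$. Let $H\subseteq G^m$ be its monodromy group, and let $H_i$ be the $i$-th projection of $H$.

We claim that $H_i=G$. The real Lie algebra of $H_i$ is a semisimple subalgebra of $\mathfrak{sl}_2(\R)^r$. It is therefore a sum of copies of $\mathfrak{sl}_2(\R)$, embedded diagonally, up to automorphisms, in disjoint sets of factors. By Fact \ref{hodge}, an orbit of $H_i(\R)^+$ contains $c_i$. So one of these copies involves the first factor.

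Suppose that this copy also involves the $k$-th factor, with $k\neq1$. Then for some isometry $\iota$ of $\HH$, the hyperbolic distance from $\iota z_1$ to $z_k$ is constant on orbits. This is impossible, because along $c_i$ the point $z_1$ fills an open set while $z_k$ is fixed. So $H_i$ contains the first factor. As $H_i$ is defined over $\Q$, it contains all the factors, and the claim is proved.

If $H\neq G^m$, then Lemma \ref{goursat} gives $i<j$ and a $\Q$-automorphism $\psi$ of $G$ carrying $c_i$ to $c_j$. It comes from a ring automorphism of $A$, and permutes the factors according to its restriction to $F$. In both $c_i$ and $c_j$, only the first coordinate is non-constant. So $\psi$ fixes the first real embedding of $F$, and is therefore the identity on $F$. By the Skolem--Noether theorem, $\psi$ is conjugation by some $\gamma\in G(\Q)$. Then $c_j=\gamma c_i$, and $\gamma\in G(\Q)^+$ because both germs lie in $\HH^r$. This contradicts the hypothesis. Hence $H=G^m$.

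Let $Z$ be the Zariski closure of $(s,a_{c_1},\ldots,a_{c_m})$ in $\C\times X^m$. The map $P_1\to\C\times X$ is a principal $B^{r-1}$-bundle. So the horizontal curve in $P_1^m$ that lifts our trajectories lies in a variety of dimension $\dim Z+2(r-1)m$. By Fact \ref{AS}, this number is at least $3rm+1$. Hence $\dim Z\geq(r+2)m+1=mn+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Consider the system $a'=v(a)$ on $X$, over $\cC$. Take solutions no two of which are interalgebraic over $\cC$. By Lemma \ref{analytic}, we may assume that they are trajectories $a_{c_1},\ldots,a_{c_m}$. The $c_i$ then lie in distinct orbits of $G(\Q)^+$. By Theorem \ref{hilbert} and Lemma \ref{basechange}, the system is strongly minimal and geometrically trivial, of order $n$.

The group $G(\Q)$ acts faithfully on the first factor of $(\PP^1)^r$. So $a_{\gamma c}=a_{\gamma'c}$ only if $\Gamma\gamma=\Gamma\gamma'$. Since $\Gamma$ has infinite index in $G(\Q)^+$, infinitely many solutions are algebraic over $\cC(a_c)$. The system is therefore not $\omega$-categorical. Finally, for $n\geq4$ it is orthogonal to every strongly minimal set of order three.
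\end{proof}

\begin{thebibliography}{99}
\bibitem{Andre} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem{BT} B. Bakker and J. Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.
\bibitem{BU} G. Baldi and D. Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, arXiv:2406.16628.
\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax-Schanuel, I}, arXiv:2102.03384.
\bibitem{Calta} K. Calta, \emph{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. 17 (2004).
\bibitem{CFN} G. Casale, J. Freitag and J. Nagloo, \emph{Ax-Lindemann-Weierstrass with derivatives and the genus 0 Fuchsian groups}, Ann. of Math. 192 (2020).
\bibitem{CHL} W. Couwenberg, G. Heckman and E. Looijenga, \emph{Geometric structures on the complement of a projective arrangement}, Publ. Math. IH\'ES 101 (2005).
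\bibitem{Deligne1} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem{Deligne2} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971).
\bibitem{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).
\bibitem{DN} Y. Duan and J. Nagloo, \emph{Algebraic independence of the solutions of the classical Lotka-Volterra system}, arXiv preprint, 2025.
\bibitem{FS} J. Freitag and T. Scanlon, \emph{Strong minimality and the $j$-function}, J. Eur. Math. Soc. 20 (2018).
\bibitem{Hrushovski} E. Hrushovski, \emph{ODEs of order 1 and a generalization of a theorem of Jouanolou}, unpublished manuscript, 1995.
\bibitem{KL} B. Klingler and L. Lerer, \emph{Abelian differentials and their periods: the bi-algebraic point of view}, arXiv preprint, 2022.
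\bibitem{LM} O. Le\'on S\'anchez and R. Moosa, \emph{Isolated types of finite rank: an abstract Dixmier-Moeglin equivalence}, arXiv:1712.00933.
\bibitem{Marker} D. Marker, \emph{Model theory of differential fields}, in Model Theory of Fields, Lecture Notes in Logic 5, Springer, 1996.
\bibitem{McM1} C. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003).
\bibitem{McM2} C. McMullen, \emph{Teichm\"uller curves in genus two: discriminant and spin}, Math. Ann. 333 (2005).
\bibitem{Moonen} B. Moonen, \emph{Linearity properties of Shimura varieties, I}, J. Algebraic Geom. 7 (1998).
\bibitem{Mumford} D. Mumford, \emph{Tata Lectures on Theta II}, Birkh\"auser, 1984.
\bibitem{PS} J. Pila and T. Scanlon, \emph{Effective transcendental Zilber-Pink for variations of Hodge structures}, arXiv:2105.05845.
\end{thebibliography}
\end{document}
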